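\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\N}{{\bf N}}
\newcommand{\R}{{\bf R}}
\newcommand{\D}{{\bf D}}
\newcommand{\Om}{\Omega}
\newcommand{\z}{\zeta}
\newcommand{\db}{\overline{\partial}}
\newcommand{\kap}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\large\bf CHEBYSHEV POLYNOMIALS on CONTINUA\\ and on PARREAU--WIDOM SETS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Chebyshev polynomials of any continuum $K$ in the complex plane satisfy $\|T_n\|_K\le c\kap(K)^n$ with an absolute constant $c$. The same estimate, with a constant depending on $K$, holds for every finite system of continua. More generally, a compact set of positive capacity admits such an estimate if and only if its Parreau--Widom constant $S$ is finite. The best constant then lies between $e^{S/3}$ and $c\,e^S\log(2+S)$.
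\end{abstract}

\section{Introduction and Main Results}

Let $K\subset\C$ be a compact set of logarithmic capacity $\kap(K)>0$. For $n\in\N$, let $T_n$ be its Chebyshev polynomial, that is, the monic polynomial of degree $n$ with the least uniform norm $\|\cdot\|_K$. Filling in the holes of $K$ changes neither this norm nor the capacity, so we take $\Om:=\C\setminus K$ to be connected. The Widom factors
$$
W_n=W_n(K):=\frac{\|T_n\|_K}{\kap(K)^n}
$$
satisfy $W_n\ge1$ and $W_n^{1/n}\to1$ (see \cite[\S5.5]{ran}). Our subject is the question of when they are bounded. Its history can be found in \cite{rev,rub}.

Suppose first that $K$ is a finite system of continua. Boundedness of $W_n$ is known for smooth components (Widom \cite{wid69}), for certain piecewise smooth ones (Totik and Varga \cite{totvar}), and for quasidisks and quasiconformal arcs (Andrievskii \cite{and16,and17}; see also \cite{andnaz}). Without geometric assumptions, the best estimate in the literature is $W_n=O(\log n)$, see \cite[Theorem 1]{and16}.\footnote{In the preprint version of \cite{and16}, inequality (2.13) bounds $\log W_n$, rather than $W_n$, by a quantity of order $\log n$. No result of \cite{and16} is used here.} Whether $W_n$ can be unbounded for such a set is the first open problem of \cite[\S3]{rev}. The answer is negative. Throughout, $c,c_1,\ldots$ stand for positive {\em absolute} constants.

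\begin{thm}\label{th1}
Let $K$ have $m<\infty$ components, and put $R:=\diam(K)/\kap(K)$. Then
\begin{equation}\label{1.1}
\|T_n\|_K\le c\,R^{m-1}\log\big(2+(m-1)\log R\big)\kap(K)^n,\quad n\in\N.
\end{equation}
In particular, $\|T_n\|_K\le c\kap(K)^n$ for every continuum $K$ and every $n\in\N$.
\end{thm}

A continuum with unbounded Widom factors was once announced and attributed to Wrase (see the discussion in \cite{rub}). By Theorem \ref{th1}, no such continuum exists.

Theorem \ref{th1} is a special case of a result on arbitrary compact sets. Let $g$ be Green's function of $\Om$ with pole at infinity. For $s>0$, let $m(s)\in\N\cup\{\infty\}$ be the number of components of
$$
K_s:=K\cup\{z\in\Om:g(z)\le s\}.
$$
Following Widom \cite{wid71}, we define the Parreau--Widom constant of $K$ by
\begin{equation}\label{1.2}
S=S(K):=\int_0^\infty(m(s)-1)\,ds\in[0,\infty].
\end{equation}
If $K$ is regular for the Dirichlet problem, then $m(s)-1$ is the number of critical points $\xi_j$ of $g$, repeated according to multiplicity, with $g(\xi_j)>s$. In that case (\ref{1.2}) takes the familiar form
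\begin{equation}\label{1.3}
S=\sum_jg(\xi_j).
\end{equation}

\begin{thm}\label{th2}
For every compact set $K\subset\C$ of positive capacity,
\begin{equation}\label{1.4}
W_n\le c\,e^{S}\log(2+S),\quad n\in\N,
\end{equation}
and
\begin{equation}\label{1.5}
\limsup_{n\to\infty}W_n\ge e^{S/3}.
\end{equation}
Thus, the Widom factors of $K$ are bounded if and only if $S(K)<\infty$.
\end{thm}

For regular sets $K\subset\R$, Christiansen, Simon, and Zinchenko \cite[Theorem 1.4]{csz} proved that $W_n\le2e^S$, and they asked whether their result extends to Parreau--Widom sets in $\C$. The converse implication for real sets was obtained in \cite{csyz} under a genericity assumption, and recently without it by Alpan and Zinchenko (see \cite{alpzin} and the account in \cite[\S1]{bay}). For sets in the plane, both implications are listed as open in \cite[\S1]{bay}.

Two examples in Section 4 show how far the upper estimates could be improved. There are sets with arbitrarily large $S$ for which $W_n\ge e^S$ for all odd $n$. Hence (\ref{1.4}) is sharp up to a constant and the factor $\log(2+S)$. We do not know whether this factor can be removed. Nor do we know the best constant for continua. Symmetric stars show that it is at least $4$ (see \cite{rub}), and we prove that it exceeds $4.1$.

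To prove (\ref{1.4}), we start with a function that is holomorphic in $\Om$ and has the right growth at infinity. We turn it into a polynomial by solving $\db$-equations alternately inside and outside level curves of a subharmonic function. The interior equations are handled by Wolff's method from the corona theorem, with Uchiyama's form of the embedding estimate (see \cite[Chapter VIII]{gar} for Wolff's argument). For the exterior ones we use a kernel of the type familiar from Bers' theory of automorphic forms \cite{ber}. The initial function is a Poincar\'e series, in the spirit of Pommerenke's approach \cite{pom} to Widom's theorem. The proof of (\ref{1.5}) combines Hadamard's inequality with a semicontinuity property of $S$. For uniformly convergent Green's functions this property is \cite[Proposition 3.1]{bay}, and the converse problem is reformulated in \cite{bay} in terms of critical points of polynomials.

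We write $a\preceq b$ if $a\le cb$ with an absolute constant $c$. Furthermore, $\D$ is the unit disk, $m_2$ is area measure, $d(z,A)$ is the distance from $z$ to a set $A$, and
$$
\partial:=\frac{\partial}{\partial z},\quad\db:=\frac{\partial}{\partial\bar z},\quad\Delta=4\partial\db,\quad
\rho(w,\z):=\left|\frac{w-\z}{1-\bar\z w}\right|\quad(w,\z\in\D).
$$
Solutions of $\db$-equations are continuous functions that satisfy them in the sense of distributions.

\section{Construction of the Polynomials}

In this section $K$ is a finite union of disjoint closed Jordan domains with analytic boundaries. We fix $n\in\N$ and $0<\kappa\le1/2$, and we put $q:=1+\kappa$.

Let $\lambda$ be the density of the hyperbolic metric of the plane domain $\Om$, normalized by $\Delta\log\lambda=\lambda^2$. The point at infinity is a puncture of $\Om$. Factoring the universal covering by the parabolic transformation that corresponds to a loop around this puncture, we obtain a holomorphic covering map $\psi:\D\setminus\{0\}\to\Om$ with a simple pole at the origin. It satisfies
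\begin{equation}\label{2.1}
\lambda(\psi(w))\,|w\psi'(w)|=\frac1{\log(1/|w|)}.
\end{equation}
In particular, $|z|\lambda(z)g(z)\to1$ as $z\to\infty$. Since $g$ is positive and harmonic in $\Om$, Harnack's inequality on the universal covering gives
\begin{equation}\label{2.2}
|\nabla g|\le\lambda g.
\end{equation}

Let $g(\cdot,\xi)$ be Green's function of $\Om\cup\{\infty\}$ with pole at $\xi$, and set
$$
H:=-\log|\nabla g|-\sum_jg(\cdot,\xi_j),\qquad U:=-H-\log(\lambda g).
$$
The singularities at the critical points cancel, so $H$ is harmonic in $\Om$. By (\ref{1.3}),
\begin{equation}\label{2.3}
H(z)=\log|z|-S+o(1),\qquad U(z)=S+o(1),\qquad z\to\infty.
\end{equation}
By (\ref{2.2}), $\Delta U=|\nabla g|^2/g^2-\lambda^2\le0$. As $z\to\partial K$, we have $g(z)=(1+o(1))|\nabla g(z)|\,d(z,K)$. Comparison with disks in $\Om$ tangent to $\partial K$ shows that $\lambda(z)d(z,K)\le1+o(1)$. Hence $\liminf U\ge0$ at $\partial K$, and the minimum principle yields
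\begin{equation}\label{2.4}
U\ge0\quad\mbox{in }\Om.
\end{equation}

We shall use the weight $e^v$, where
$$
u:=ng,\qquad v:=u-qU-\kappa\log u-1.
$$
With the harmonic function $h:=u+qH-\kappa\log n-1$, this can be written as
\begin{equation}\label{2.5}
v=h+q\log\lambda+\log g.
\end{equation}
Therefore, by (\ref{2.2}),
\begin{equation}\label{2.6}
0\le\Delta v=q\lambda^2-\frac{|\nabla g|^2}{g^2}\le\frac32\lambda^2.
\end{equation}
Let $\ell:=\max(v,0)$ on $\{u>1\}$, and let $\ell:=0$ on the rest of $\C$. By (\ref{2.4}), $v\le0$ on $\{u=1\}$. Thus $\ell$ is continuous and subharmonic in $\C$, vanishes near $K$, and coincides with the smooth function $v$ wherever it is positive. According to (\ref{2.3}),
\begin{equation}\label{2.7}
\ell(z)=n\log|z|-\kappa\log\log|z|+O(1),\quad z\to\infty.
\end{equation}

Fix once and for all a smooth function $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,-1/2]$ and $1$ on $[1/2,\infty)$. For $t\ge2$, let
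$$
\chi_t:=\chi(\ell-t),\qquad\Sigma_t:=\{z:|\ell(z)-t|<1\}.
$$
The function $\chi_t$ is smooth in $\C$, and $\db\chi_t$ has compact support in $\Sigma_t$.

\begin{lem}\label{lem1}
There is a holomorphic function $F$ in $\Om$ such that $|F|\preceq1$ on $\Sigma_2$ and
$$
\lim_{z\to\infty}\frac{F(z)}{z^n}=A:=e^{-(1+2\kappa)S}\kap(K)^{-n}.
$$
\end{lem}

\pf{Proof} Put $r:=1+2\kappa$. The function $(u+rH)(\psi(w))-r\log|w\psi'(w)|$ is harmonic in $\D\setminus\{0\}$. By (\ref{2.3}), it equals $n\log|\psi(w)|+\log A+o(1)$ as $w\to0$. Hence it is $\log|E|$ for a function $E$ that is holomorphic in $\D\setminus\{0\}$ and satisfies $E(w)/\psi(w)^n\to A$ as $w\to0$. By (\ref{2.1}),
\begin{equation}\label{2.8}
|E(w)|=e^{u(z)-rU(z)}\left(\frac{\log(1/|w|)}{g(z)}\right)^r,\quad z=\psi(w).
\end{equation}
For $z\in\Om$, the function $g(\psi(\cdot),z)$ is positive and superharmonic in $\D$, with logarithmic poles at the preimages of $z$. It majorizes the sum of Green's functions of $\D$ with these poles. At the origin this gives Lindel\"of's inequality
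\begin{equation}\label{2.9}
\sum_{\psi(w)=z}\log\frac1{|w|}\le g(z).
\end{equation}
Define
$$
F(z):=\sum_{\psi(w)=z}E(w).
$$
By (\ref{2.8}) and (\ref{2.9}), the moduli of the terms add up to at most $e^{u-rU}$. Locally the terms are holomorphic functions of $z$, so $F$ is holomorphic by Vitali's theorem.

As $z\to\infty$, one preimage $w_0$ tends to $0$. For it, $E(w_0)/z^n\to A$ and $\log(1/|w_0|)/g(z)\to1$. By (\ref{2.8}) and (\ref{2.9}), the remaining terms contribute $o(e^{u(z)})=o(|z|^n)$. Thus $F(z)/z^n\to A$.

On $\Sigma_2$ we have $u>1$ and $u-qU-\kappa\log u<4$. Together with (\ref{2.4}), this gives $\frac32U>\frac u2-4$, whence $U>\log u-3$. Consequently,
$$
\log|F|\le u-qU-\kappa U<4+\kappa(\log u-U)<6\quad\mbox{on }\Sigma_2.
$$
\eop

The next two lemmas are proved in Section 3. In both of them $t\ge4$.

\begin{lem}\label{lem2}
Let $a$ be holomorphic in $\Sigma_2$ with $|a|\le1$. Then the equation $\db b=a\,\db\chi_2$ has a solution in $\{\ell<t+1\}$ such that $|b|\preceq t$.
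\end{lem}

\begin{lem}\label{lem3}
Let $a$ be holomorphic in $\Sigma_t$ with $|a|\le1$. Then the equation $\db b=a\,\db\chi_t$ has a solution in $\{\ell>1\}$ such that $|b|\preceq\kappa^{-1}te^{\ell-t}$.
\end{lem}

We apply these lemmas in turn, starting with $a_0:=F|_{\Sigma_2}$. Suppose that a bounded holomorphic function $a_k$ in $\Sigma_2$ has been defined. Lemma \ref{lem2} provides $b_k$ with
$$
\db b_k=a_k\db\chi_2,\qquad|b_k|\preceq t\|a_k\|_{\Sigma_2}\quad\mbox{in }\{\ell<t+1\}.
$$
This function is holomorphic in $\Sigma_t$, so Lemma \ref{lem3} provides $b_k^*$ with
$$
\db b_k^*=b_k\db\chi_t,\qquad|b_k^*|\le c_1\kappa^{-1}t^2e^{\ell-t}\|a_k\|_{\Sigma_2}\quad\mbox{in }\{\ell>1\}.
$$
In turn, $b_k^*$ is holomorphic in $\Sigma_2$, and we let $a_{k+1}:=-b_k^*|_{\Sigma_2}$.

Take $t:=c_2\log(1/\kappa)$, where $c_2$ is so large that $t\ge4$ and $c_1\kappa^{-1}t^2e^{3-t}\le1/2$ for all $0<\kappa\le1/2$. Then $\|a_k\|_{\Sigma_2}\preceq2^{-k}$. Consider
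$$
\beta_k:=(1-\chi_t)b_k+\chi_2b_k^*,
$$
where each product is extended by zero to $\C$. Since $\chi_t=0$ on $\Sigma_2$ and $\chi_2=1$ on $\Sigma_t$, the two terms containing $\db\chi_t$ cancel, and we get
$$
\db\beta_k=(a_k-a_{k+1})\db\chi_2,\qquad|\beta_k|\preceq2^{-k}(t+e^\ell).
$$
The series $\beta:=\sum_{k\ge0}\beta_k$ converges locally uniformly in $\C$, and
$$
\db\beta=F\db\chi_2,\qquad|\beta|\preceq t+e^\ell.
$$
Hence
$$
P_n:=\frac{\chi_2F-\beta}{A}
$$
is an entire function. By (\ref{2.7}), $\beta(z)=o(|z|^n)$ as $z\to\infty$, so $P_n$ is a monic polynomial of degree $n$. On $K$ we have $\chi_2=\ell=0$, and therefore $\|P_n\|_K\preceq t/A$. This means that
$$
W_n\preceq e^{(1+2\kappa)S}\log\frac1\kappa.
$$
The choice $\kappa=1/(2+S)$ leads to the following statement.

\begin{thm}\label{th3}
Inequality (\ref{1.4}) holds, with an absolute constant, for every finite union of disjoint closed Jordan domains with analytic boundaries.
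\end{thm}

\section{Estimates for the $\db$-Equation}

We begin with a conformally invariant form of Wolff's lemma. We include the proof because we need the bound at interior points as well as on the boundary. In the next two lemmas, $O\subset\C$ is a bounded open set whose components are simply connected, $M\ge1$, and $\phi\in C^\infty(O)$ is a subharmonic function with $0\le\phi\le M$.

\begin{lem}\label{lem4}
If $V\in C^\infty(O)$ and $|V|^2+|\partial V|\le\Delta\phi$, then the equation $\db b=V$ has a solution in $O$ with $|b|\le22M$.
\end{lem}

\pf{Proof} The components can be treated separately. Under a conformal map $\Psi$, the function $V$ is replaced by $(V\circ\Psi)\overline{\Psi'}$ and $\phi$ by $\phi\circ\Psi$, and the hypothesis is preserved. So we may take $O=\D$. Two solutions differ by a holomorphic function, so by Montel's theorem it suffices to solve the problem in smaller concentric disks. We may therefore assume that $V$ and $\phi$ are smooth near $\overline\D$.

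Write $\oint$ for the mean value over the unit circle, $\|\cdot\|_p$ for the norm in the Hardy space $H^p$, and $d\tau:=(2\pi)^{-1}\log(1/|w|)\,dm_2(w)$. Green's formula reads $\oint G=G(0)+\int_\D\Delta G\,d\tau$. For holomorphic $f$ we have $\Delta|f|^2=4|f'|^2$ and $\Delta(|f|^2e^{\phi/M})\ge|f|^2\Delta\phi/M$. Hence, for $f\in H^2$,
\begin{equation}\label{3.1}
4\int_\D|f'|^2d\tau\le\|f\|_2^2,\qquad\int_\D|f|^2\Delta\phi\,d\tau\le eM\|f\|_2^2.
\end{equation}
Let $b_0$ be any solution that is smooth in $\overline\D$, and let $f$ be a polynomial with $f(0)=0$ and $\|f\|_1=1$. Write $f=f_1f_2$ with $\|f_1\|_2=\|f_2\|_2=1$. Green's formula, the Cauchy--Schwarz inequality, and (\ref{3.1}) give
$$
\left|\oint b_0f\right|=4\left|\int_\D\big(f_1f_2\,\partial V+(f_1'f_2+f_1f_2')V\big)d\tau\right|\le4eM+4\sqrt{eM}\le18M.
$$
By duality, there is $f_0\in H^\infty$ such that $b:=b_0-f_0$ satisfies $|b|\le18M$ almost everywhere on the circle. Since $|\Delta b|=4|\partial V|\le4\Delta\phi$, the bounded function $\re(\alpha b)+4\phi$ is subharmonic whenever $|\alpha|=1$. It is therefore at most $22M$ in $\D$.
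\eop

\begin{lem}\label{lem5}
Let $y:O\to\R$ be continuous. Suppose that on $\Sigma:=\{|y|<1\}$ it is smooth and satisfies $|\nabla y|^2+|\Delta y|\le\Delta\phi$. If $a$ is holomorphic in $\Sigma$ and $|a|\le1$, then the equation $\db b=a\,\db(\chi\circ y)$ has a solution in $O$ with $|b|\preceq M$.
\end{lem}

\pf{Proof} Fix a smooth function $\eta:\R\to[0,1]$ with compact support in $(-1,1)$ and with $\eta=1$ on $[-1/2,1/2]$. Put $\theta:=\eta\circ y$ and $V:=a\,\db(\chi\circ y)$. Both $V$ and $\theta^2|a|^2$, extended by zero, are smooth in $O$. We have
$$
|V|^2+|\partial V|\preceq\theta^2|a'|^2+\Delta\phi
$$
and
$$
\Delta(\theta^2|a|^2)\ge4\theta^2|a'|^2-8\theta|a'||\nabla\theta|-|\Delta(\theta^2)|\ge2\theta^2|a'|^2-c_3\Delta\phi.
$$
Thus Lemma \ref{lem4} applies, with a large absolute multiple of $\theta^2|a|^2+(c_3+1)\phi$ in place of $\phi$.
\eop

We return to the setting of Section 2. Fix a smooth convex function $\Theta$ on $\R$ that vanishes on $(-\infty,-3/2]$, satisfies $\Theta'\ge1$ and $\Theta''\ge1$ on $[-1,1]$, and is affine on $[2,\infty)$.

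\pf{Proof of Lemma \ref{lem2}} The set $O:=\{\ell<t+1\}$ is bounded by (\ref{2.7}). Its components are simply connected by the maximum principle. The function $\phi:=\Theta(\ell-2)$ is smooth, because it vanishes where $\ell\le1/2$. Moreover, $0\le\phi\preceq t$ in $O$, and where $\ell>0$,
$$
\Delta\phi=\Theta''(\ell-2)|\nabla\ell|^2+\Theta'(\ell-2)\Delta\ell.
$$
It remains to apply Lemma \ref{lem5} with $y=\ell-2$.
\eop

For the exterior problem we use the universal covering map $p:\D\to\Om$, for which $\lambda(p(w))|p'(w)|=2/(1-|w|^2)$. Let $\Gamma$ be its group of deck transformations.

\begin{lem}\label{lem6}
If $V$ is a Borel function with $|V|\le\lambda e^v$ in $\Om$, then the equation $\db b=V$ has a solution in $\Om$ with $|b|\le4\kappa^{-1}e^v$.
\end{lem}

\pf{Proof} Let $Y:=(e^v/g)\circ p$. By (\ref{2.5}), $(1-|w|^2)^qY(w)=2^qe^{h(p(w))}|p'(w)|^{-q}$. This is the modulus of a zero-free holomorphic function $G$ in $\D$. Consider the kernel
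$$
k(w,\z):=\frac{G(w)}{G(\z)}\left(\frac{1-|\z|^2}{1-\bar\z w}\right)^{2q-1}\frac1{w-\z},
$$
with the principal branch of the power. It is meromorphic in $w$, with a single pole, of residue $1$, at $w=\z$. With $\rho=\rho(w,\z)$, the identity $1-\rho^2=(1-|w|^2)(1-|\z|^2)/|1-\bar\z w|^2$ gives
\begin{equation}\label{3.2}
|k(w,\z)|=\frac{Y(w)}{Y(\z)}\,\frac{(1-\rho^2)^q}{\rho\,(1-|\z|^2)}.
\end{equation}
For $\gamma\in\Gamma$, the functions $k(\gamma w,\gamma\z)\gamma'(\z)$ and $k(w,\z)$ of $w$ have the same modulus, by (\ref{3.2}), and the same residue at $\z$. Hence
\begin{equation}\label{3.3}
k(\gamma w,\gamma\z)\gamma'(\z)=k(w,\z).
\end{equation}
Put $\widetilde V:=(V\circ p)\overline{p'}$ and
$$
\widetilde b(w):=\frac1\pi\int_\D k(w,\z)\widetilde V(\z)\,dm_2(\z).
$$
We have $|\widetilde V(\z)|\le2Y(\z)g(p(\z))/(1-|\z|^2)$. We use (\ref{3.2}), move $w$ to the origin by an automorphism of $\D$, and apply the mean value property of the harmonic function $g\circ p$. This yields
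\begin{align*}
\frac1\pi\int_\D|k\widetilde V|\,dm_2&\le\frac{2Y(w)}\pi\int_\D\frac{(1-\rho^2)^q}{\rho}\,\frac{g(p(\z))\,dm_2(\z)}{(1-|\z|^2)^2}\\
&=4Y(w)g(p(w))\int_0^1(1-x^2)^{\kappa-1}dx\le\frac4\kappa\,e^{v(p(w))}.
\end{align*}

If $w$ stays in a compact subset of $\D$ and $|\z|$ is close to $1$, then $|k(w,\z)|/|k(0,\z)|$ is bounded. Thus, locally, $\widetilde b$ differs by a holomorphic function from the Cauchy transform of the restriction of $\widetilde V$ to a compact subdisk. It follows that $\widetilde b$ is continuous and $\db\widetilde b=\widetilde V$. Finally, (\ref{3.3}) and the relation $\widetilde V(\gamma\z)\overline{\gamma'(\z)}=\widetilde V(\z)$ show that $\widetilde b$ is $\Gamma$-invariant. Hence $\widetilde b=b\circ p$, and $b$ is the required solution.
\eop

\pf{Proof of Lemma \ref{lem3}} We first solve the equation in hyperbolic disks of a fixed radius. Then we patch these solutions together and remove the error by Lemma \ref{lem6}.

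Let $w_0\in\D$ and $B:=\{w:\rho(w,w_0)<1/3\}$. We claim that in $B\cap\{\ell\circ p>1\}$ there is a function $b_B$ with
\begin{equation}\label{3.4}
\db b_B=(a\circ p)\,\db(\chi_t\circ p),\qquad|b_B|\preceq te^{\ell\circ p-t}.
\end{equation}
After composing $p$ with an automorphism of $\D$, we may assume that $w_0=0$. Let $\widetilde v:=v\circ p$. By (\ref{2.6}), $0\le\Delta\widetilde v\le6(1-|w|^2)^{-2}<8$ in $B$. Let $\re f$, with $f$ holomorphic in $B$, be the harmonic function that agrees with $\widetilde v$ on $\partial B$. Then
\begin{equation}\label{3.5}
0\le\re f-\widetilde v\le2\left(\tfrac19-|w|^2\right)<\tfrac14.
\end{equation}

By the minimum principle, the components of $\{w\in B:\re f(w)>1\}$ are simply connected. On them $\widetilde v>0$, and hence $u\circ p\ne1$. Let $O$ be the union of those components on which $u\circ p>1$. Then $O$ contains $B\cap\{\ell\circ p>1\}$, and $\ell\circ p=\widetilde v$ in $O$. Put
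$$
y:=\widetilde v-t,\qquad\phi:=\Theta(-y)+c_4|w|^2,
$$
so that
$$
\Delta\phi=\Theta''(-y)|\nabla y|^2-\Theta'(-y)\Delta y+4c_4.
$$
The derivative $\Theta'$ is bounded and $0\le\Delta y<8$. Hence, for a large $c_4$, the function $\phi$ is subharmonic and $\Delta\phi\ge|\nabla y|^2+|\Delta y|$ on $\{|y|<1\}$. Also, $0\le\phi\preceq t$ in $O$. On $O\cap\{|y|<1\}$ the holomorphic function $(a\circ p)e^{t-f}$ has modulus at most $e$. We apply Lemma \ref{lem5} to this function and multiply the solution by $e^{f-t}$. In view of (\ref{3.5}), this proves (\ref{3.4}).

Next we construct an invariant partition of unity. Split $\Om$ into a locally finite family of Borel sets, each contained in an evenly covered disk whose lifts have $\rho$-diameter less than $1/10$. The lifts $A_\nu$ of these sets form a locally finite partition of $\D$, and $\Gamma$ permutes them freely. Choose points $w_\nu\in A_\nu$ compatibly with this action, and let $B_\nu:=\{w:\rho(w,w_\nu)<1/3\}$. Put
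$$
\omega_\nu(w):=\int_{A_\nu}\sigma\big(\rho(w,\z)^2\big)\frac{dm_2(\z)}{(1-|\z|^2)^2}.
$$
Here $\sigma\ge0$ is a fixed smooth function that vanishes on $[1/100,\infty)$, normalized so that the same integral over $\D$ equals $1$. Then $\omega_\nu$ is smooth with compact support in $B_\nu$, the family $\{\omega_\nu\}$ is locally finite and is permuted by $\Gamma$, and
$$
\sum_\nu\omega_\nu=1,\qquad\sum_\nu|\nabla\omega_\nu(w)|\preceq\frac1{1-|w|^2}.
$$

For one index $\nu$ in each orbit, take a solution $b_\nu$ of (\ref{3.4}) with $B=B_\nu$, and transfer it to the other indices by $\Gamma$. The sum $\sum_\nu\omega_\nu b_\nu$ is $\Gamma$-invariant, so it equals $b'\circ p$ for a function $b'$ on $\{\ell>1\}$. On this set,
$$
|b'|\preceq te^{\ell-t},\qquad\db b'=a\,\db\chi_t+V,
$$
where $(V\circ p)\overline{p'}=\sum_\nu b_\nu\db\omega_\nu$. Therefore $|V|\preceq te^{-t}\lambda e^v$. Extend $V$ by zero to $\Om$. Lemma \ref{lem6} gives $b''$ with $\db b''=V$ and $|b''|\preceq\kappa^{-1}te^{v-t}$. The function $b:=b'-b''$ has the required properties.
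\eop

This completes the proof of Theorem \ref{th3}. From now on, $K$ is an arbitrary compact set of positive capacity with connected complement. We recall two elementary facts about the sets $K_s$. First, $\C\setminus K_s$ is a domain with Green's function $g-s$, so that $\kap(K_s)=e^s\kap(K)$. Second, by the minimum principle, every nonempty relatively open and closed subset of $K_s$ meets $K$. By compactness, so does every component of $K_s$. Consequently, $m(s)$ is nonincreasing and does not exceed the number of components of $K$.

We also use the representation
\begin{equation}\label{3.6}
g(z)=\int\log|z-\z|\,d\mu(\z)-\log\kap(K),
\end{equation}
where $\mu$ is the equilibrium measure of $K$. By Frostman's theorem, it extends $g$ to a nonnegative function in $\C$.

\pf{Proof of (\ref{1.4})} We may assume that $S(K)<\infty$. By Theorem \ref{th3}, it suffices to find sets $L\supset K$ of the kind considered there, with $S(L)\le S(K)$ and with $\kap(L)$ arbitrarily close to $\kap(K)$.

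Fix $s>0$. Since $m(s)<\infty$, we have $K_s=K'\cup X$, where $K'$ is a finite union of nondegenerate continua and $X$ is a finite, possibly empty, set of isolated points. The set $K'$ is regular. Let $g_0$ and $g_0(\cdot,x)$ be Green's functions of its complement with poles at $\infty$ and $x$. Note that $g_0=g-s$ outside $K_s$. For $\delta,r>0$, put
$$
g_\delta:=g_0-\delta\sum_{x\in X}g_0(\cdot,x),\qquad L^r:=K'\cup\{z\notin K':g_\delta(z)\le r\}.
$$
The compact set $L^r$ contains $K_s$ in its interior. By the maximum principle its complement is connected, and Green's function of this complement is $g_\delta-r$. By the minimum principle, every component of $L^r$ meets $K_s$. Since $L^r\supset K_{s+r}$, it follows that $L^r$ has at most $m(s+r)$ components.

Take $L:=L^r$, where $r$ is not a critical value of $g_\delta$. Then $L$ is a finite union of disjoint closed Jordan domains with analytic boundaries. Its level sets are $L_\tau=L^{r+\tau}$, $\tau>0$, and they have at most $m(\tau)$ components. Thus $S(L)\le S(K)$. Finally,
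$$
\log\frac{\kap(L)}{\kap(K)}=s+r+\delta\sum_{x\in X}g_0(x),
$$
which can be made arbitrarily small.
\eop

\pf{Proof of Theorem \ref{th1}} By (\ref{3.6}), $g\le\log R$ on the convex hull of $K$. Hence $m(s)=1$ for $s\ge\log R$, while $m(s)\le m$ for all $s$. Thus $S\le(m-1)\log R$, and (\ref{1.1}) follows from (\ref{1.4}).
\eop

\section{Estimates from Below}

Put $t_n:=\|T_n\|_K$ and $Q_n:=T_n/t_n$, with $T_0=Q_0=1$. The Bernstein--Walsh lemma gives $|Q_n|\le e^{ng}$ in $\C$. Hence
$$
\varphi_n:=ng-\log|Q_n|
$$
is nonnegative and superharmonic in $\Om\cup\{\infty\}$, and $\varphi_n(\infty)=\log W_n$. It majorizes the sum of Green's functions with poles at the zeros of $T_n$ in $\Om$. This gives the well-known inequality
\begin{equation}\label{4.1}
\sum_{x\in\Om,\ T_n(x)=0}g(x)\le\log W_n.
\end{equation}

We compare $K$ with the lemniscates $\Lambda_n:=\{z:|Q_n(z)|\le1\}\supset K$. Green's function of $\C\setminus\Lambda_n$ is $n^{-1}\log|Q_n|$. So, by (\ref{1.3}),
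\begin{equation}\label{4.2}
nS(\Lambda_n)=\sum_{T_n'(\xi)=0}\log^+|Q_n(\xi)|.
\end{equation}

\begin{lem}\label{lem7}
For $n\ge2$,
$$
nS(\Lambda_n)\le(n-1)\log W_n+2\sum_{k=1}^{n-1}\log W_k.
$$
\end{lem}

\pf{Proof} After a dilation we may assume that $\kap(K)=1$, so that $t_k=W_k$. For $|\alpha|=1$, let $z_1,\ldots,z_n$ be the roots of the equation $Q_n=\alpha$, and let $D(\alpha):=\prod_{i<j}|z_i-z_j|^2$. On the one hand,
$$
D(\alpha)=\prod_{i=1}^n|T_n'(z_i)|=n^nt_n^{n-1}\prod_{T_n'(\xi)=0}|Q_n(\xi)-\alpha|.
$$
On the other hand, $D(\alpha)=|\det(T_k(z_i))|^2$, where $1\le i\le n$ and $0\le k\le n-1$. For these $k$ we have $|Q_k|\le e^{(n-1)g}$, so Hadamard's inequality gives
$$
D(\alpha)\le n^n\prod_{k=1}^{n-1}t_k^2\ \exp\Big(2(n-1)\sum_{i=1}^ng(z_i)\Big).
$$
By (\ref{3.6}),
$$
\sum_{i=1}^ng(z_i)=\log t_n+\int\log|Q_n(\z)-\alpha|\,d\mu(\z).
$$
We take logarithms and average over $\alpha$. The mean value of $\log|w-\alpha|$ is $\log^+|w|$, and $|Q_n|\le1$ on the support of $\mu$. Using (\ref{4.2}), we arrive at
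$$
(n-1)\log t_n+nS(\Lambda_n)\le2\sum_{k=1}^{n-1}\log t_k+2(n-1)\log t_n.
$$
\eop

\begin{lem}\label{lem8}
If the sequence $W_n$ is bounded, then $S(K)\le\limsup_{n\to\infty}S(\Lambda_n)$.
\end{lem}

\pf{Proof} By (\ref{4.1}), the zeros of all the $T_n$ lie in a bounded set, and the number of zeros of $T_n$ in any compact subset of $\Om$ is bounded independently of $n$. We pass to a subsequence along which the zeros accumulate in $\Om$ only at the points of a discrete, relatively closed set $Z\subset\Om$. Harnack's inequality in the domain $(\Om\cup\{\infty\})\setminus Z$ shows that, on each of its compact subsets, the functions $\varphi_n$ with large $n$ are uniformly bounded. Hence, along the subsequence,
\begin{equation}\label{4.3}
n^{-1}\log|Q_n|\to g\quad\mbox{locally uniformly in }\Om\setminus Z.
\end{equation}

Let $s>0$, and let $N\in\N$ satisfy $N\le m(s)$. Split $K_s$ into $N$ disjoint nonempty compact sets $A_1,\ldots,A_N$. Each of them meets $K$. Choose $\delta>0$ so that the sets $O_i:=\{z:d(z,A_i)<\delta\}$ have disjoint closures and their boundaries miss the countable set $Z$. These boundaries are compact subsets of $\Om\setminus Z$ on which $g>s$. By (\ref{4.3}), for large $n$ the set $\{|Q_n|\le e^{ns}\}$ misses every $\partial O_i$. It meets every $O_i$, because it contains $K$. So the number $m_n(s)$ of its components is at least $N$.

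Thus $\liminf m_n(s)\ge m(s)$ along the subsequence, for every $s>0$. Since $S(\Lambda_n)=\int_0^\infty(m_n(s)-1)\,ds$, the assertion follows from Fatou's lemma.
\eop

\pf{Proof of (\ref{1.5})} If the sequence $W_n$ is unbounded, there is nothing to prove. Otherwise, Lemmas \ref{lem7} and \ref{lem8} yield
$$
S(K)\le\limsup_{n\to\infty}S(\Lambda_n)\le3\limsup_{n\to\infty}\log W_n.
$$
This completes the proof of Theorem \ref{th2}.
\eop

We conclude with the two examples announced in Section 1.

\pf{Example 1} Let $K:=\{z:|z^2-x^2|\le1\}$, where $x>1$. Then $g(z)=\frac12\log|z^2-x^2|$ in $\Om$, and $S=g(0)=\log x$. For odd $n$ the polynomial $T_n$ is odd, so (\ref{4.1}) gives $W_n\ge e^S$.

\pf{Example 2} Let $B$ be the union of the disk $\{|\z+9/40|\le41/40\}$ and the segment $[-2,-5/4]$. A disk of radius $r_1$ with a radial segment reaching to distance $r_2$ from its center has capacity $(r_1+r_2)^2/(4r_2)$. Thus $\kap(B)=392/355$.

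The boundary circle passes through $\pm i$, so the map $J(\z):=\frac12(\z-1/\z)+\frac34$ is univalent outside the disk. Hence $E:=\C\setminus J(\C\setminus B)$ is a continuum of capacity $196/355$. It contains the points $J(-2)=0$ and $J(\pm i)=\frac34\pm i$.

For $k\ge2$, the set $K^{(k)}:=\{z:z^k\in E\}$ is a continuum of capacity $\kap(E)^{1/k}$. By uniqueness and rotational symmetry, its Chebyshev polynomial of degree $2k-1$ has the form $z^{k-1}(z^k-a)$. At one of the points where $z^k=\frac34\pm i$, its modulus is at least $(5/4)^{1-1/k}$. Therefore,
$$
\liminf_{k\to\infty}W_{2k-1}(K^{(k)})\ge\frac54\left(\frac{355}{196}\right)^2>4.1.
$$

\end{document}
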